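# The monodromy of Hurwitz spaces in degree at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the monodromy group of the Hurwitz space of simply branched covers of $\mathbb P^1$ of degree $d$ and genus $g$ is the full alternating group, for all $d\ge5$ and $g\ge0$. We also prove a full monodromy theorem over any base curve and with any special fibres. It needs only five simple branch points, or three if $d$ is odd, and these bounds are sharp.

## 1. Introduction

Let $\mathcal H_{d,g}$ be the space of connected, simply branched covers of $\mathbb P^1$ of degree $d$ and genus $g$. It is a finite unramified cover of the space $\mathcal P_b$ of sets of $b=2g+2d-2$ points of $\mathbb P^1$, and it is connected by Clebsch's theorem. Eisenbud, Elkies, Harris and Speiser [EEHS] asked for its monodromy group.

**Previous results.** For $d=3$ the group is $\mathrm{PSp}(2g+2,\mathbb Z/3)$, by Cohen [C]. For $d=4$ it was bounded above in [EEHS] and determined by Allcock and Hall [AH]. When $g>1$ it is the wreath product of $\mathrm{Sp}(2g+2,\mathbb Z/2)$ by $\mathrm{PSp}(2g+4,\mathbb Z/3)$.

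For $d\ge5$, the best general result I know is the full-monodromy theorem of Roberts and Venkatesh [RV]. It applies to many finite groups, but requires every branching type to occur sufficiently many times. For fixed $d\geq 5$, it shows that the monodromy group of $\mathcal H_{d,g}$ is alternating or symmetric for all sufficiently large $g$.

**New results.** The first theorem settles every remaining case of the question.

**Theorem A.** *For all $d\ge5$ and $g\ge0$, the monodromy group of $\mathcal H_{d,g}\to\mathcal P_b$ is exactly the alternating group on the fibre.*

For the second, let $Y$ be a compact Riemann surface, $Q\subset Y$ a finite set, $F=Y\setminus Q$, and $P\subset F$ a set of $r$ points. Let $X$ be the set of isomorphism classes of degree $d$ covers of $Y$ that have monodromy group $S_d$, are simply branched over each point of $P$, and are unbranched outside $P\cup Q$. The branching over $Q$ is arbitrary.

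The braid group $B=\pi_1(\mathrm{Conf}_r(F),P)$ acts on $X$. Its orbits correspond to the components of the Hurwitz space over $\mathrm{Conf}_r(F)$. Let $T\lhd B$ be the subgroup generated by all half twists. Then $B/T\cong H_1(F;\mathbb Z)$.

**Theorem B.** *Let $d\ge5$. Suppose that $r\ge5$, or that $r\ge3$ and $d$ is odd. Then the image of $T$ in $\mathrm{Sym}(X)$ contains $\prod_O\mathrm{Alt}(O)$, where $O$ runs over the orbits of $T$.*

*Consequently the monodromy group $G$ of each component satisfies*
$$\mathrm{Alt}(m)^{|\mathcal A|}\le G\le \mathrm{Sym}(m)\wr\mathcal A .$$
*Here $\mathcal A$ is the finite quotient of $H_1(F;\mathbb Z)$ that regularly permutes the $T$-orbits in that component, and $m$ is their common size.*

The bounds on $r$ do not grow with $d$, with the genus of $Y$, or with $|Q|$. Section 7 shows that they cannot be lowered. Theorem B does not list the orbits, but known connectedness theorems make it explicit.

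**Corollary C.** *Let $d\ge5$.*

1. *Fix any partition $\mu$ of $d$ and any $g\ge0$. The space of connected genus $g$ covers of $\mathbb P^1$ with profile $\mu$ over $\infty$ and simple branching elsewhere has alternating or symmetric monodromy group.*
2. *If $Q=\emptyset$ and $r\ge2d$ is even, the Hurwitz space is connected and $\mathcal A=H_1(Y;\mathbb Z/2)$.*

The idea is that the cycles of a half twist have the pairwise coprime lengths $1,2,3$. We use this to prove primitivity. A theorem of Guest and Spiga, which depends on the classification of finite simple groups, then gives the alternating group. Theorem A uses only Sections 2 and 3.

## 2. Arcs and their types

We identify a transposition with its support. Two transpositions *overlap* if they share exactly one point.

An *arc* is an embedded path in $F$ that joins two distinct points of $P$ and otherwise misses $P$. Write $\tau_a$ for the half twist along an arc $a$. For $x\in X$, the local monodromies at the two ends of $a$, compared along $a$, are transpositions $s,t$. The *type* of $a$ for $x$ is the order of $st$. It is $1$, $2$ or $3$ according as $s$ and $t$ are equal, disjoint or overlapping.

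A *disc* means a closed disc $D\subset F$ whose boundary misses $P$ and carries a base point. Disjoint paths in $D$ from the base point to the points of $D\cap P$ give a *tuple* $(\sigma_1,\dots,\sigma_k)$ of transpositions. Any two of these paths form an arc. The standard half twists $\beta_i$ of $D$ act by
$$(\sigma_i,\sigma_{i+1})\mapsto(\sigma_{i+1},\ \sigma_{i+1}\sigma_i\sigma_{i+1}),$$
and leave the monodromy outside $D$ unchanged. Hence $\tau_a^kx=x$ whenever $a$ has type $k$ for $x$.

**Lemma 1.** *Let $\mathrm{Stab}_T(x)\le L\le T$. If an arc $a$ has type $1$ for some member of $Lx$, or has different types for two members of $Lx$, then $\tau_a\in L$.*

*Proof.* The group $L$ contains the stabilizer in $T$ of every member of $Lx$, and $1,2,3$ are pairwise coprime. ∎

We use the following result [GS, Theorem 1.1]. If a finite primitive group $G$ contains an element with no cycle whose length equals its order, then
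$$\mathrm{Alt}(m)^\ell\trianglelefteq G\le \mathrm{Sym}(m)\wr \mathrm{Sym}(\ell)$$
for some $m\ge5$ and $k,\ell\ge1$. The action is the product action on $\Delta^\ell$, where $\Delta$ is the set of $k$-subsets of $\{1,\dots,m\}$.

**Lemma 2.** *Let $G$ be a finite primitive group. Suppose $G$ is generated by permutations each of which has a $2$-cycle, a $3$-cycle, and no longer cycle. Then $G$ contains the alternating group.*

*Proof.* The quoted theorem applies, and we may assume $k\le m/2$. For each generator $\tau$, the elements $\tau^2$ and $\tau^3$ are nontrivial and have disjoint supports.

Suppose $\ell\ge2$. By primitivity some generator $\tau$ permutes the coordinates nontrivially. Then so does one of $\tau^2,\tau^3$, and that element fixes at most $|\Delta|^{\ell-1}$ points. But every nontrivial element of the wreath product moves at least $2|\Delta|^{\ell-1}$ points. So the supports meet, a contradiction.

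Thus $\ell=1$. Suppose $k\ge2$, and regard a generator $\tau$ as an element of order $6$ in $\mathrm{Sym}(m)$. If it has a $6$-cycle, choose a $k$-set meeting that cycle in $\min(k,3)$ consecutive points. Otherwise it has a $2$-cycle and a $3$-cycle, and we choose a $k$-set meeting each in one point. These choices are possible because $k\le m/2$ and $m\ge5$. The chosen set has an orbit of length $6$, a contradiction. Hence $k=1$. ∎

## 3. Proof of Theorem A

Here $X$ consists of the $b$-tuples of transpositions that generate $S_d$ and have product $1$, up to conjugation. The group $B=T$ is generated by the mutually conjugate elements $\beta_1,\dots,\beta_{b-1}$, and it acts transitively.

### Primitivity

Let $\mathrm{Stab}(x)\subsetneq L\le B$, and choose $y\in Lx$ with $y\ne x$. We show that $L=B$.

The transpositions in a tuple are the edges of a connected graph on $d\ge5$ vertices. By Whitney's theorem [W], an isomorphism between the line graphs of two connected simple graphs with at least five vertices comes from an isomorphism of the graphs. So for some $i<j$, the order of $\sigma_i\sigma_j$ is different for $x$ and $y$.

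Move these two entries to positions $1,2$ by a braid, conjugating $L$ accordingly. Lemma 1 gives $\beta_1\in L$. After exchanging $x$ and $y$ if necessary, $\sigma_1\ne\sigma_2$ in $x$.

Among all braid translates of the pair $(x,L)$, choose one with $k\geq 2$ maximal subject to two conditions: $\beta_1,\dots,\beta_{k-1}\in L$, and $\sigma_1,\dots,\sigma_k$ are not all equal. Suppose $k<b$.

Let $\Sigma$ be the set of transpositions that can be brought to position $k$ by $\langle\beta_1,\dots,\beta_{k-1}\rangle$. It contains $\sigma_1,\dots,\sigma_k$. If two of these overlap, it contains all three sides of their triangle.

Any $\sigma_j$ with $j>k$ can be moved unchanged to position $k+1$ by a braid that commutes with $\beta_1,\dots,\beta_{k-1}$. By Lemma 1 and the maximality of $k$, either $\sigma_j$ is disjoint from every member of $\Sigma$, or it overlaps every member. The second case occurs for some $j$, because the graph is connected.

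No transposition overlaps all three sides of a triangle, or three disjoint transpositions. We may therefore assume $\{\sigma_1,\dots,\sigma_k\}=\{(12),(34)\}$. But then every $\sigma_j$ preserves $\{1,2,3,4\}$, contrary to $d\ge5$. Hence $k=b$ and $L=B$.

### Cycle lengths

If $\sigma_1\ne\sigma_2$, then $\langle\sigma_3,\dots,\sigma_b\rangle$ is transitive, because it contains $\sigma_1\sigma_2$. It therefore equals $S_d$ and has trivial centralizer, so $\beta_1$ moves the class of the tuple. Thus the cycle of $\beta_1$ through any class has length equal to the order of $\sigma_1\sigma_2$.

A connected graph on at least five vertices has overlapping edges, and the tuple $((12),(12),(23),(23),(34),(34),\dots)$ has disjoint ones. So lengths $2$ and $3$ both occur. By Lemma 2, the monodromy group contains $\mathrm{Alt}(X)$.

### The sign

Let $\Phi(n)$ be the number of $n$-tuples of transpositions that generate $S_d$ and have product $c=(12)(34)$. The $2$-cycles of $\beta_1$ correspond to the orbits of the centralizer of $c$ on such tuples of length $b-2$. The centralizer acts freely, so the number of $2$-cycles is
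$$n_g=\frac{\Phi(2d-4+2g)}{8\,(d-4)!}.$$
We must show that $n_g$ is even.

Consider a fixed permutation of cycle type $(\mu_1,\dots,\mu_\ell)$, and put $C=\prod_i\mu_i^{\mu_i}/(\mu_i-1)!$. By Hurwitz's formula, it has $(d+\ell-2)!\,d^{\ell-3}C$ transitive factorizations into $d+\ell-2$ transpositions. By Goulden–Jackson [GJ] and Vakil [V], it has
$$\frac{(d+\ell)!\,C}{24}\Big(d^\ell-d^{\ell-1}-\sum_{i=2}^\ell(i-2)!\,e_i(\mu)\,d^{\ell-i}\Big)$$
transitive factorizations into $d+\ell$ transpositions, where $e_i$ is the $i$th elementary symmetric function. For $c$ we have $\ell=d-2$ and $C=16$. So
$$n_0=2d^{d-5}\frac{(2d-4)!}{(d-4)!},\qquad n_1\in\frac{(2d-2)!}{12\,(d-4)!}\,\mathbb Z,$$
and both are even.

Now let $W$ be a Young subgroup containing $c$. The number of $n$-tuples of transpositions of $W$ with product $c$ is
$$|W|^{-1}\sum_{\chi\in\mathrm{Irr}(W)}\chi(1)\chi(c)\,\omega_\chi^n,$$
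where $\omega_\chi\in\mathbb Z$ is the scalar by which the sum of the transpositions of $W$ acts. The character values are integers, and $|W|$ divides $d!$. By Möbius inversion over set partitions, $d!\sum_n\Phi(n)\xi^n/n!$ is a Laurent polynomial in $e^\xi$ with integer coefficients.

This series is even in $\xi$, and it vanishes to order at least $2d-4$ by Riemann–Hurwitz. Setting $\eta=e^\xi+e^{-\xi}-2$, we obtain
$$d!\sum_n\Phi(n)\frac{\xi^n}{n!}=\sum_{j\ge d-2}p_j\eta^j,\qquad p_j\in\mathbb Z .$$

Write $\eta^j/(2j)!=\sum_{m\ge j}u_{m,j}\,\xi^{2m}/(2m)!$, so that $u_{j,j}=1$. The identity $(\eta^j)''=j^2\eta^j+2j(2j-1)\eta^{j-1}$ gives $u_{m+1,j}=j^2u_{m,j}+u_{m,j-1}$. Hence all $u_{m,j}$ are integers. Comparing coefficients,
$$n_g=\sum_{i=0}^g u_{d-2+g,\,d-2+i}\;q_i,\qquad q_i=\frac{(2d-4+2i)!}{8\,d!\,(d-4)!}\,p_{d-2+i}.$$

Since $n_0$ and $n_1$ are even integers, so are $q_0$ and $q_1$. For $i\ge2$, the number $q_i$ is an integer multiple of
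$$\frac{(2d)!}{8\,d!\,(d-4)!}=3\binom{2d}{d}\binom d4,$$
which is even. So every $n_g$ is even, and every $\beta_i$ acts as an even permutation. This proves Theorem A. ∎

## 4. Finding arcs on a general surface

In Sections 4–6 we assume the hypotheses of Theorem B.

We recall some standard facts about $B$. The squares of half twists generate the kernel $N$ of the surjection from the pure braid group to $\pi_1(F^r)$. Thus $B/N\cong\pi_1(F)\wr S_r$ and $B/T\cong H_1(F;\mathbb Z)$. The group $B$ is transitive on isotopy classes of arcs. Since $r\ge3$, every class in $B/T$ is represented by moving one point along a loop that misses a given arc. Hence all half twists are conjugate within $T$.

Fix $x\in X$ and a disc $D$. Let $H\le S_d$ be the monodromy group of $x$ outside $D$. Then $H$ and the tuple of $D$ together generate $S_d$.

A path $\gamma$ outside $D$ from the base point to $p\in P\setminus D$, otherwise missing $P$, determines a transposition $t(\gamma)\in H$. We call $\gamma$ a *tail* if it is embedded. Adjoining a neighbourhood of a tail to $D$ appends $t(\gamma)$ to the tuple.

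**Lemma 3.** *The transpositions of the tails to $p$ generate a normal subgroup of $H$.*

*Proof.* The elements $t(\gamma)$, for all paths $\gamma$ to $p$, form a conjugacy class of $H$. We show that each lies in the stated subgroup, by induction on the number of double points of a generic $\gamma$. We use the standard device of pushing a crossing off the end of a path.

Write $\gamma=\gamma_1\gamma_2\gamma_3$, cutting at the two visits to the last double point. Put $\gamma''=\gamma_1\gamma_3$. Obtain $\gamma'$ from $\gamma$ by pushing the earlier strand along $\gamma_3$ and over $p$. Both paths have fewer double points, and $t(\gamma)=t(\gamma'')t(\gamma')t(\gamma'')$. ∎

Suppose the tuple of $D$ is a single transposition or a pair of distinct transpositions, with total support $A$. Then $H$ contains the product of the tuple, so the entries of the tuple preserve the orbits of $H$. Hence $H$ is transitive. The orbits of a nontrivial normal subgroup of $H$ therefore form an $H$-invariant partition into parts of equal size at least $2$.

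**Lemma 4.** *Suppose the tuple of $D$ is one transposition or two overlapping ones. Then every $p\in P\setminus D$ has a tail $\gamma$ with $|t(\gamma)\cap A|=1$.*

*Proof.* Otherwise the normal subgroup of Lemma 3 preserves $A$, so $A$ is a union of parts of the associated partition. As $|A|$ is prime, $A$ is a single part. The partition is then invariant under $\langle H,\mathrm{Sym}(A)\rangle=S_d$, which is impossible. ∎

Apply Lemma 4 twice and then twist the first two points. This shows that any three points of $P$ lie in a disc with tuple $((12),(23),(34))$, after renumbering the sheets. We call such a disc a *path disc* for $x$.

Now let $a$ be an arc of type $2$, and let $D$ be a thin disc around it, with tuple $((12),(34))$. Call $a$ *exceptional* for $x$ if the transposition of every tail preserves $A=\{1,2,3,4\}$.

**Lemma 5.** *Suppose $a$ is exceptional. Then $d$ is even, so $r\ge5$. After renumbering, $H$ preserves a partition into pairs $\{1,3\},\{2,4\},\{5,6\},\dots$. One can choose disjoint tails to the points of $P\setminus D$ whose transpositions are any prescribed pairs of this partition.*

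*Proof.* Take the partition into orbits of the normal subgroup generated by the transpositions of all tails. The set $A$ is a union of parts. If $1$ and $2$ were in the same part, the partition would be invariant under $\langle H,(12)\rangle=S_d$. So the parts are pairs as stated, and each $t(\gamma)$ is one of these pairs.

The transitive action of $H$ on the pairs thus factors through $\pi_1(F\setminus D)$. In particular, $t(\gamma)$ depends only on the homotopy class of $\gamma$ in $F\setminus D$. Starting from any disjoint tails and pushing their endpoints around loops, we can give them arbitrary homotopy classes. ∎

**Lemma 6.** *An arc $a$ has type $3$ for $x$ if and only if $x$ lies in a $3$-cycle of $\tau_a$. Every half twist has both a $2$-cycle and a $3$-cycle on every $T$-orbit.*

*Proof.* Let $a$ be of type $3$, or non-exceptional of type $2$. A thin disc around $a$, with tuple $(\sigma_1,\sigma_2)$, has a tail whose transposition $t$ satisfies $|t\cap A|=1$.

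If $\tau_ax=x$, some permutation $\zeta$ centralizes $H$ and conjugates $(\sigma_1,\sigma_2)$ to $(\sigma_2,\sigma_2\sigma_1\sigma_2)$. It preserves $A$ and $t$, so it has a fixed point. Since $H$ is transitive, $\zeta=1$, contrary to $\sigma_1\ne\sigma_2$. So $\tau_a$ moves $x$. The first assertion follows.

Arcs of types $2$ and $3$ exist in a path disc. If the one of type $2$ is exceptional, Lemma 5 gives a disc with tuple $((12),(34),(13),(56))$. Its first and fourth paths form an arc of type $2$, and its third path shows that this arc is not exceptional. The second assertion now follows from the conjugacy of half twists in $T$. ∎

## 5. A cover is determined by the types of its arcs

This section provides the replacement for Whitney's theorem. We use the contractible set $D$ as a base point.

**Proposition 7.** *Let $D$ be a path disc for $x\in X$.*

(i) *If $y\in X$, and every arc with both ends in $D$ has the same type for $x$ and $y$, then $x=y$.*

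(ii) *The arcs with both ends in $D$ that have type $1$ or $3$ for $x$ generate $\pi_1(F,D)$.*

The difficulty is that arcs must be embedded. We produce them with the following lemma.

**Lemma 8.** *Let $M=\Pi\backslash\mathbb H$ be a hyperbolic surface. Let $\gamma:[-R,R]\to\mathbb H$ be a unit speed geodesic such that $\gamma(-t)$ and $\gamma(t)$ have distinct images in $M$ for $0<t\le R$. Then some path from $\gamma(-R)$ to $\gamma(R)$ projects to an embedded path in $M$ and has its interior in the open ball of radius $R$ about $\gamma(0)$.*

*Proof.* Choose $t_0>0$ so that $\gamma([-t_0,t_0])$ embeds in $M$. For $t_0\le t\le R$, the images of $\gamma(\pm t)$ are two distinct points moving at unit speed. Extend their velocities to a compactly supported, time-dependent vector field on $M$ of length at most $1$. Its flow carries the short segment to an embedded path. The lifted flow moves each point by at most $R-t_0$, so the lifted path is as required. ∎

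*Proof of Proposition 7.* We prove (i) and (ii) in parallel.

**Setup.** Remove from $F$ the points of $P\setminus D$, and further points outside $D$ if necessary, to get a hyperbolic surface $M=\Pi\backslash\mathbb H$. Choose $z$ in the interior of $D$ and on no closed geodesic. Let $Z\subset\mathbb H$ be its preimage.

The restriction of $x$ to $M\setminus D$ extends to a connected cover $\bar x$ of $M$ branched only at $z$. It has a single ramification point, of index $4$. Up to isotopy, $x$ is obtained from $\bar x$ by a modification inside an arbitrarily small round disc about $z$.

In case (i), the tuple of $y$ on $D$ has the same pairwise types as $((12),(23),(34))$, so it is conjugate to that tuple. Fix an isomorphism $x|_D\cong y|_D$, and define $\bar y$ in the same way as $\bar x$. In case (ii), let $K\le\Pi$ be generated by those of the stated arcs that lie in $M$. It suffices to prove $K=\Pi$.

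Pull the covers back to $\mathbb H$, and choose a base point $o\notin Z$. A *leg* is a path $\lambda$ from $o$ to $Z$ that otherwise misses $Z$. Let $A_\lambda$ be the set of four sheets of $\bar x$ over $o$ that come together at the end of $\lambda$. In case (i), the fixed local isomorphism gives an injection $\theta_\lambda$ from $A_\lambda$ to the fibre of $\bar y$ over $o$. Loops $h$ at $o$ act on the fibres, with
$$A_{h\lambda}=hA_\lambda,\qquad\theta_{h\lambda}=h\theta_\lambda h^{-1}.$$

A *cord* is a path with both ends in $Z$ that otherwise misses $Z$. Up to homotopy it has the form $\lambda^{-1}\mu$ for legs $\lambda,\mu$. We call it *bad*:

- in case (i), if $\theta_\lambda\cup\theta_\mu$ is not a well-defined injective function;
- in case (ii), if $A_\lambda\cap A_\mu\ne\emptyset$ and the class of the cord in $\Pi$ is not in $K$.

Badness does not depend on $o$ or on the chosen legs, and it is $\Pi$-invariant.

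**Step 1: it suffices to show that no cord is bad.** Suppose none is. In case (i), the union of all the $\theta_\lambda$ is an injection, equivariant for $\pi_1(M\setminus\{z\})$. Since $\bar x$ is connected, it is an isomorphism $\bar x\to\bar y$. It extends the given identification near the ramification point, so $x=y$.

In case (ii), every loop in the total space of $\bar x$ based at the ramification point projects into $K$. The same holds for $x$, since the two covering maps are homotopic. So $x$ factors through the unbranched cover of $M$ defined by $K$. As $x$ is ramified and $S_d$ is primitive, $K=\Pi$.

**Step 2: a finite test.** Let $U$ be an open ball containing $o$. Let $\lambda_1,\dots,\lambda_n$ be embedded legs in $U$, disjoint except at $o$, one to each point of $U\cap Z$. We claim that if no $\lambda_i^{-1}\lambda_j$ is bad, then no cord in $U$ is bad.

The group $\pi_1(U\setminus Z)$ is generated by loops that act as $4$-cycles on the sets $A_{\lambda_i}$. Every leg in $U$ is homotopic to some $h\lambda_i$. In case (i), $\bigcup_i\theta_{\lambda_i}$ is an injection that commutes with these generators, so it extends every $\theta_{h\lambda_i}$.

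In case (ii), give two points of $Z$ the same colour when a path between them has class in $K$. For each colour, take the union of the corresponding sets $A_{\lambda_i}$. These unions are disjoint, and hence invariant. The claim follows in both cases.

**Step 3: a minimal ball.** Suppose a bad cord exists. Let $R$ be the infimum of the radii of open balls containing one. By Step 2 such a ball contains at least two points of $Z$, so $R>0$. Translating by $\Pi$ and taking a limit of centres, we find an open ball $U$, of radius $R$ and centre $c$, such that every larger concentric ball contains a bad cord.

Take $o\in U$. Choose disjoint legs to the points of $\overline U\cap Z$, lying in $U$ except possibly for their ends. Let those that end on $\partial U$ arrive radially. Applying Step 2 to a slightly larger ball, we find two of these legs $\lambda,\mu$ such that $\lambda^{-1}\mu$ is bad.

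A cord with interior in $U$ lies in a ball of smaller radius, unless its ends are antipodal points of $\partial U$. To see this, move the centre slightly towards the ends that lie on $\partial U$. So the ends $z_0,z_1$ of $\lambda,\mu$ are antipodal. Moreover, if $\nu_1,\dots,\nu_n$ are the chosen legs that end inside $U$, then none of $\nu_i^{-1}\nu_j$, $\nu_i^{-1}\lambda$, $\nu_i^{-1}\mu$ is bad.

Put $W=\bigcup_i A_{\nu_i}$, and in case (i) put $\theta=\bigcup_i\theta_{\nu_i}$. We have shown:

- in case (i), both $\theta\cup\theta_\lambda$ and $\theta\cup\theta_\mu$ are injective functions;
- in case (ii), $A_\lambda\cap A_\mu\cap W=\emptyset$.

**Step 4: constructing arcs.** Let $u,v$ be the points of the diameter $[z_0,z_1]$ at distance $\varepsilon$ from $z_0,z_1$. Let $U'$ be the open ball with diameter $[u,v]$. Take $D$ to be the round disc of radius $2\varepsilon$ about $z$.

For small $\varepsilon$, the ball $U'$ contains the legs $\nu_i$, the lifts of $D$ about their ends, and the parts of $\lambda,\mu$ before $u,v$. Each of these legs meets the lifts of $D$ only in a terminal segment.

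The remaining lifts of $D$ contain no point of $(\Pi u\cup\Pi v)\cap\overline{U'}$ other than $u$ and $v$. Indeed, suppose $\phi\in\Pi$ satisfies $\phi z_0\notin U$ and $\phi u\in\overline{U'}$. Then
$$R\le \operatorname{dist}(\phi z_0,c)\le\operatorname{dist}(\phi z_0,\phi u)+\operatorname{dist}(\phi u,c)\le R .$$
Equality forces $\phi c=c$, so $\phi=1$. The same argument applies to $v$.

Since $z$ is on no closed geodesic, only finitely many pairs of points of $[z_0,z_1]$ have the same image in $M$. Move $v$ slightly along the diameter so that the midpoint of $[u,v]$ is not the midpoint of such a pair. The properties above persist, and Lemma 8 now applies to $[u,v]$.

Enclose the first two branch points of $D$ in a tiny subdisc $D'$. We treat $D'$ as a single point with monodromy a $3$-cycle. By a homeomorphism of $D$ fixing its boundary, place $D'$ at the image of $u$ and the third branch point at the image of $v$.

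Along $\lambda$, three of the sheets in $A_\lambda$ come together at $u$. Along $\mu$, two of the sheets in $A_\mu$ come together at $v$. These two are consecutive in the boundary $4$-cycle, because that cycle is the product of their transposition and a $3$-cycle.

A Dehn twist just inside $\partial D$ rotates both subsets by one step. We can therefore write $A_\lambda=\{a_k\}$ and $A_\mu=\{b_k\}$, with $k\in\mathbb Z/4$, so that for each $k$ some choice of the homeomorphism gives the subsets
$$A_\lambda\setminus\{a_k\}\quad\text{and}\quad\{b_k,b_{k+1}\}.$$

Fix $k$. Lemma 8 gives a tail from $D'$ to the third point. Its lift has interior in $U'$ and ends on $\partial U'$. So the lift is homotopic to $\lambda^{-1}h\mu$, with the legs truncated at $u,v$, for some loop $h$ in $U'$ avoiding the branch points.

The loop $h$ is a product of loops that follow some $\nu_i$ and then run inside the lift of $D$ at its end. Hence $h$ fixes all sheets of $x$ outside $W$. In case (i), it also fixes all sheets of $y$ outside $\theta(W)$, and it commutes with $\theta$.

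Twisting inside $D'$ cycles the three transpositions on its three sheets. So for each pair $e\subset A_\lambda\setminus\{a_k\}$, the tail extends to an arc whose two transpositions for $x$ are
$$e\quad\text{and}\quad h\{b_k,b_{k+1}\}.\tag{$*$}$$
In case (i), its transpositions for $y$ are $\theta_\lambda e$ and $h\theta_\mu\{b_k,b_{k+1}\}$. Its class in $\Pi$ is that of $\lambda^{-1}\mu$.

**Step 5: the contradiction.** In case (ii), $a_j=b_l$ for some $j,l$. This sheet is outside $W$. Choose $k\in\{l-1,l\}$ with $k\ne j$, and choose $e\ni a_j$. The two pairs in $(*)$ then meet, so the arc has type $1$ or $3$. Its class lies in $K$, so $\lambda^{-1}\mu$ is not bad, a contradiction.

In case (i), write $[\,\cdot\,]$ for the indicator of a statement, and put
$$\delta(a,b)=[a=b]-[\theta_\lambda a=\theta_\mu b]\qquad(a\in A_\lambda,\ b\in A_\mu).$$
For each $k$ we also have $\delta(a,b)=[a=hb]-[\theta_\lambda a=h\theta_\mu b]$. Indeed, if $b\in W$, both expressions vanish by Step 3. If $b\notin W$, then $h$ fixes both $b$ and $\theta_\mu b$.

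The type of an arc determines the size of the intersection of its two transpositions. Since $x$ and $y$ have the same types,
$$\sum_{a\in e}\big(\delta(a,b_k)+\delta(a,b_{k+1})\big)=0$$
for each of the three pairs $e\subset A_\lambda\setminus\{a_k\}$. It follows that
$$\delta(a_j,b_k)+\delta(a_j,b_{k+1})=0\qquad(j\ne k).$$
For fixed $j$, the four numbers $\delta(a_j,b_k)$ therefore have the same absolute value. By the definition of $\delta$, at most two of them are nonzero. Hence $\delta=0$. This says that $\lambda^{-1}\mu$ is not bad, again a contradiction. ∎

**Corollary 9.** *If $x,y\in X$ have the same arcs of type $3$, then $x=y$.*

*Proof.* Suppose $x\ne y$. By Proposition 7(i) and symmetry, we may assume that some arc $a$ has type $2$ for $x$ and type $1$ for $y$. Let its tuples be $((12),(34))$ and $(s,s)$. For any tail, the transposition in $x$ overlaps both or neither of $(12),(34)$, because the corresponding statement holds in $y$. So $a$ is exceptional for $x$.

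By Lemma 5 we have $r\ge5$, and there is a disc with tuples
$$x:\ ((12),(34),(13),(13),(13)),\qquad y:\ (s,s,t_3,t_4,t_5).$$
Each $t_i$ overlaps $s$, and no two of the $t_i$ overlap. Two of them contain the same point of $s$, and so they are equal. After braiding the last three points, $t_4=t_5$.

Both covers are now trivial over the boundary of a small disc around the last two points. Dragging this disc around a loop leaves each cover unchanged outside the disc, and conjugates the repeated transposition by the monodromy of the loop. This is the classical move used in [GHS, §2].

Outside the small disc, $x$ still has monodromy group $S_d$, since $(13)$ still occurs. So some braid changes the tuples to
$$((12),(34),(13),(15),(15))\quad\text{and}\quad(s,s,t_3,t,t).$$
The new covers still have the same arcs of type $3$. But $(15)$ overlaps $(12)$ and not $(34)$, a contradiction. ∎

## 6. Proofs of Theorem B and Corollary C

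**Proposition 10.** *Let $\mathrm{Stab}_T(x)\le L\le T$. If $\tau_a\in L$ for one arc $a$ of type $3$ for $x$, then $L=T$.*

*Proof.* Call an arc *good* if its half twist lies in $L$. Types refer to $x$.

**Step 1.** *If a disc with three branch points contains a good arc $a$ of type $3$, then all its arcs of type $3$ are good.*

Choose the tuple $(\sigma_1,\sigma_2,t)$ so that $\beta_1=\tau_a$, and put $A=\sigma_1\cup\sigma_2$. Under powers of $\beta_1$, the second entry runs through the three transpositions of $A$.

If $t$ meets $A$, its products with these three do not all have the same order. Lemma 1 gives $\beta_2\in L$, so every arc in the disc is good.

If $t$ misses $A$, all arcs ending at the third point have type $2$. Then $L$ contains the standard generators of the pure braid group of the disc. An arc of type $3$ joins the first two points, so it is the image of $a$ under a pure braid. Hence it is good.

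**Step 2.** *Every arc $b$ of type $3$ is good.*

First suppose that the good arc $a$ joins $p_1$ to $p_2$, and that $b$ joins $p_1$ to a third point $p_3$. We use induction on the number of interior crossings of $a$ and $b$. If there are none, apply Step 1.

Otherwise let $e$ be the segment of $a$ from $p_2$ to the nearest crossing. A neighbourhood of $b\cup e$ is a disc with three branch points. It contains the arc $b'$ obtained by pushing $b$ along $e$ over $p_2$. It also contains the arc $b''$ that follows $b$ from $p_3$ and then runs beside $e$ to $p_2$. Both arcs share exactly one end with $a$ and have fewer crossings with it.

Based at the crossing, the pairs of transpositions of $b$, $b'$, $b''$ are
$$(\sigma_1,\sigma_3),\qquad(\sigma_1,\sigma_2\sigma_3\sigma_2),\qquad(\sigma_2,\sigma_3).$$
If $b''$ does not have type $3$, then $\sigma_2$ commutes with $\sigma_3$, and $b'$ has type $3$. So one of the two has type $3$ and is good by induction. By Step 1, $b$ is good.

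If $b$ shares no end or both ends with $a$, Lemma 4 gives an arc of type $3$ that shares exactly one end with each of $a$ and $b$. Apply the preceding case twice.

**Step 3.** *Every arc is good.*

Arcs of types $1$ and $3$ are good, and $\tau_b^2$ fixes $x$ when $b$ has type $2$. So $L$ contains $N$.

For a path $\alpha$ in $F$ between distinct points of $P$, let $s_\alpha\in B/N\cong\pi_1(F)\wr S_r$ be the involution that exchanges its ends along $\alpha$. It depends only on the homotopy class of $\alpha$, and it is the image of $\tau_\alpha$ when $\alpha$ is an arc. For consecutive paths $\alpha,\beta$ through three distinct points, $s_{\alpha\beta}=s_\beta s_\alpha s_\beta$.

Take any three points $p_1,p_2,p_3\in P$ and a path disc $D$ containing them. Its two standard half twists have type $3$, so all arcs in $D$ are good. For $i\ne j$, let $K_{ij}\subset\pi_1(F,D)$ consist of the classes of paths $\alpha$ from $p_i$ to $p_j$ with $s_\alpha\in L/N$. For distinct $i,j,k$ we have
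$$1\in K_{ij},\qquad K_{ji}=K_{ij}^{-1},\qquad K_{ij}K_{jk}\subset K_{ik}.$$
So the six sets coincide and form a subgroup. By Proposition 7(ii), this subgroup is $\pi_1(F,D)$. Thus all arcs between these three points are good. The points were arbitrary, so $L=T$. ∎

*Proof of Theorem B.* Suppose $\mathrm{Stab}_T(x)\subsetneq L\le T$, and choose $y\in Lx$ with $y\ne x$. By Corollary 9, some arc has type $3$ for exactly one of $x,y$. Its half twist lies in $L$ by Lemma 1, and Proposition 10 gives $L=T$. So $T$ is primitive on each orbit $O$. By Lemmas 6 and 2, $|O|\ge5$ and the induced group contains $\mathrm{Alt}(O)$.

Let $\Gamma$ be the image of $T$ in $\mathrm{Sym}(X)$. Its commutator subgroup lies in $\prod_O\mathrm{Alt}(O)$ and surjects onto each factor. Suppose it is not the whole product. By the standard lemma on subdirect products of nonabelian simple groups (compare [AH, Lemma 7]), its projection to some $\mathrm{Alt}(O)\times\mathrm{Alt}(O')$, with $O\ne O'$, is the graph of an isomorphism.

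Extend this isomorphism to $\psi:\mathrm{Sym}(O)\to\mathrm{Sym}(O')$. Since $\Gamma$ normalizes the graph and $\mathrm{Alt}(O')$ has trivial centralizer, $\psi(\tau|_O)=\tau|_{O'}$ for all $\tau\in T$.

An outer automorphism of $S_6$ sends cycle type $(3,2,1)$ to a $6$-cycle, and half twists have no $6$-cycles. So in all cases $\psi$ is induced by a bijection $O\to O'$, which is $T$-equivariant. By Lemma 6, corresponding covers have the same arcs of type $3$. This contradicts Corollary 9.

The statement about components follows because $B/T$ is abelian, and a transitive abelian permutation group is regular. ∎

*Proof of Corollary C.* (1) Here $F=\mathbb C$, so $B=T$. Riemann–Hurwitz gives $r\ge d-1$, so the hypothesis of Theorem B holds. Connected covers have monodromy group $S_d$, since that group is transitive and generated by transpositions. By Kluitmann [K, Theorem 1], the braid group is transitive on the $r$-tuples of transpositions that generate $S_d$ and have a given product. So the covers with profile $\mu$ form one orbit.

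(2) Connectedness for $r\ge2d$ is [GHS, Theorem 1.1]. We have $\mathcal A=H_1(Y;\mathbb Z)/\Lambda$, where $\Lambda$ is the image of a stabilizer in $B$.

Choose a cover that is trivial outside a disc and whose tuple ends with two equal transpositions. Dragging that pair around any loop outside the disc fixes the cover. So $\Lambda\supset2H_1(Y;\mathbb Z)$.

Conversely, the sign of the monodromy defines a double cover branched over $P$. Half twists fix it. Pushing one branch point around a loop changes it by the mod $2$ Poincaré dual of that loop. So $\Lambda\subset2H_1(Y;\mathbb Z)$. ∎

## 7. Sharpness

We show that the product statement of Theorem B fails for $r=2$ and every $d\geq 5$, and for $r=4$ and every even $d\ge6$. Take $F=\mathbb C^*$. It suffices to find two distinct, isomorphic $T$-orbits of size at least $3$.

**The case $r=2$.** Composing a cover with $z\mapsto p_1p_2/z$ gives an isomorphism of Hurwitz spaces over $\mathrm{Conf}_2(\mathbb C^*)$ that exchanges the profiles over $0$ and $\infty$. Take these profiles to be $(d-2,1,1)$ and $(d)$.

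Consider the cover with tuple $((12),(23))$ and monodromy $(3\,4\cdots d)$ around $0$. A permutation that centralizes both this cycle and $(123)$ fixes $3$, and hence is trivial. So the half twist moves the cover in a $3$-cycle, and the orbit has at least three elements.

**The case $r=4$, $d=2n\ge6$.** Consider genus $0$ covers with profile $(1,1,n-1,n-1)$ over $0$ and $(n,n)$ over $\infty$. They have the form $q_1q_2^{n-1}/q_3^n$ for binary quadratic forms $q_i$. A general one is therefore the restriction of
$$f=X_1X_2^{n-1}/X_3^n$$
to a smooth conic in $\mathbb P^2$. The conic is unique up to the one-dimensional diagonal torus preserving $f$.

This family has dimension $4$, so by Riemann–Hurwitz its general member has four simple branch points in $\mathbb C^*$. A proper intermediate cover would be unbranched over $\mathbb C^*$, hence totally ramified over $0$. The part $1$ in the profile forces such a cover to be trivial. So the monodromy group is primitive, and it contains a transposition. Hence it is $S_d$.

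Let $(U_1:U_2:U_3)$ be the tangent line of the conic at $(X_1:X_2:X_3)$. Away from the coordinate lines, this point is critical for $f$ exactly when
$$(U_1X_1:U_2X_2:U_3X_3)=(1:n-1:-n).$$
This condition is symmetric between the conic and its dual. It implies $f(U)f(X)=\kappa$, where $\kappa=(n-1)^{n-1}/(-n)^n$. So $\kappa/f$ on the dual conic has the same four branch points, with the profiles over $0$ and $\infty$ exchanged.

Duality thus gives a birational map over $\mathrm{Conf}_4(\mathbb C^*)$ between two distinct components of the Hurwitz space. As both are finite étale covers, they are isomorphic. Their $T$-orbits have at least three elements, because Lemma 4 and the first assertion of Lemma 6 use only $r\ge3$. ∎
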